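\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\Gtwo}{\mathbf{G}_2}
\newcommand{\Imo}{\operatorname{Im}\mathbb{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ZI}{\mathcal{Z}_{\mathrm{I}}}
\newcommand{\ZII}{\mathcal{Z}_{\mathrm{II}}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Almost positive curvature on the Grassmannian of oriented $2$-planes in $\R^8$}
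\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a non-negatively curved metric on the Grassmannian of oriented $2$-planes in $\R^8$ whose sectional curvature is positive away from a subset of codimension two. To our knowledge, the only simply connected irreducible symmetric space of higher rank previously known to admit almost positive curvature was the Grassmannian of oriented $2$-planes in $\R^7$. The same construction gives almost positively curved metrics on $S^m\times S^m$ for every $m\geq 2$.
\end{abstract}

\section{Introduction}

Few closed manifolds are known to carry positive sectional curvature, and this has led to the study of two weaker conditions. A non-negatively curved metric is \textit{quasi-positively curved} if there is a point at which all $2$-planes have positive curvature. It is \textit{almost positively curved} if such points are dense. Examples can be found in \cite{Wi,EK,Ke,KT,DW}.

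Compact symmetric spaces of rank at least $2$ are a basic test case. Wilking \cite{Wi} found almost positively curved metrics on $S^2\times S^3$ and $S^6\times S^7$. Recent preprints construct positively curved metrics on $S^2\times S^2$ \cite{BH,FW}, $S^2\times S^3$ \cite{GFL1} and $S^3\times S^3$ \cite{GFL2}; see also \cite{Pr}. All of these spaces are reducible.

In the irreducible case, Kerr and Tapp \cite{KT} found a quasi-positively curved metric on the oriented Grassmannian $Gr_2(\R^7)$, and DeVito and Nance \cite{DN} proved that it is almost positively curved. DeVito and Nance remark that their method does not appear to reach any other irreducible symmetric space of higher rank. We know of no further simply connected example, even of quasi-positive curvature. Our main result provides one.

\begin{theorem}\label{main}
The Grassmannian $Gr_2(\R^8)=SO(8)/(SO(2)\times SO(6))$ admits real analytic metrics of almost positive curvature. One such metric is invariant under $SU(3)$. Another is positively curved outside of a closed subset of codimension two.
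\end{theorem}

For the second metric, the positively curved points form a connected set. By contrast, the points with a zero-curvature plane in \cite{DN} include a separating hypersurface $\C P^2\times S^5$. To describe our exceptional sets, we identify $\R^8$ with the octonions $\OO$.

\begin{theorem}\label{main2}
Let $U\subseteq \Imo$ be a subspace of dimension $1$ or $2$. Then $Gr_2(\R^8)$ has a non-negatively curved real analytic metric, invariant under the subgroup of $\Gtwo$ fixing $U$ pointwise, with the following property. There is a zero-curvature plane at $P\in Gr_2(\R^8)$ iff the orthogonal projection of $1$ to $P$ is perpendicular to $U$.
\end{theorem}

The proof also applies to an infinite family of reducible rank $2$ symmetric spaces.

\begin{theorem}\label{main3}
For every $m\geq 2$, the product $S^m\times S^m$ admits a real analytic metric of almost positive curvature which is invariant under the diagonal action of $O(m)$.
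\end{theorem}

We do not obtain positive curvature everywhere. Also, unlike the metric of \cite{DN}, ours do not descend to the unoriented Grassmannian.

We begin by Cheeger deforming the symmetric metric along the chain $\Gtwo\subseteq Spin(7)\subseteq SO(8)$. This leaves two families of flat tori. The first covers $Gr_2(\R^8)$, and the second lies in $Gr_2(\R^7)$. We then perturb the metric so that almost every torus of the first family gains curvature to second order, while all the other tori remain exactly flat and totally geodesic. This exactness is what preserves non-negative curvature.

The method of minimizing a second variation transversally to a family of flat tori is due to Brendle and Hung \cite{BH}, who applied it to the Cheeger--M\"uter metric \cite{Ch,Zi} on $S^2\times S^2$. Our Proposition \ref{model} is a variant of their second order estimate and of those of Fang and Wu \cite[Proposition 2.1]{FW} and Guo, Fang and Lu \cite{GFL2}. In particular, \cite{FW} also uses products of $1$-forms and the Gauss and Codazzi equations, and two families of tori already occur in \cite{GFL2}. We need spheres of unequal radii and tensors which do not disturb the second family, so we prove the estimate in full.

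Section \ref{oct} contains the octonionic preliminaries. In Section \ref{metric}, we find the zero-curvature planes of the Cheeger deformed metrics and write down the perturbation. Its second variation is estimated in Section \ref{var}. We determine the zero-curvature planes of the perturbed metric in Section \ref{apc}, and deduce the three theorems in Section \ref{zero}.

\section{\texorpdfstring{$\Gtwo$, $Spin(7)$}{G2, Spin(7)} and the Octonions}\label{oct}

We refer to \cite{Ha} for the following standard facts. Any two octonions generate an associative subalgebra, and $\langle xy,z\rangle=\langle y,\bar xz\rangle=\langle x,z\bar y\rangle$. The form $\varphi(x,y,z)=\langle xy,z\rangle$ is alternating on $\Imo$. The automorphism group $G=\Gtwo$ is transitive on orthonormal pairs in $\Imo$. The stabilizer of a unit vector $n\in\Imo$ is $SU(3)$, which acts in the standard way on $\{1,n\}^\perp$, the complex structure being left multiplication by $n$.

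We identify $\Lambda^2\OO$ with $\mathfrak{so}(8)$ by $(u\wedge v)(z)=\langle u,z\rangle v-\langle v,z\rangle u$, and use the inner product with $\langle X,u\wedge v\rangle=\langle Xu,v\rangle$. An oriented plane with orthonormal basis $u,v$ is identified with $u\wedge v$. Thus $Gr_2(\R^8)$ is an adjoint orbit in $\mathfrak{so}(8)$.

For $x\in\Imo$, let $L_x,R_x\in\mathfrak{so}(8)$ denote left and right multiplication by $x$. Then $L_x+R_x=2(1\wedge x)$ and $|L_x|^2=|R_x|^2=4|x|^2$. Hence there is an orthogonal splitting into $G$-modules
$$\mathfrak{so}(8)=\fg\oplus\{L_x+2R_x\}\oplus\{L_x\},\qquad |L_x+2R_x|^2=12|x|^2.$$
The sum $\fk$ of the first two summands is the Lie algebra of a subgroup $K\cong Spin(7)$. This subgroup contains $G$, is transitive on $S^7$, and normalizes $\{L_x\}$.

Let $p_1,p_2:\mathfrak{so}(8)\rightarrow\Imo$ be the adjoints of $x\mapsto L_x$ and $x\mapsto R_x$, and set $q=p_1+2p_2$. For orthonormal $u,v$ and $X\in\mathfrak{so}(8)$, we have
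\begin{equation}\label{pform}
p_1(u\wedge v)=v\bar u,\qquad p_2(u\wedge v)=\bar uv,\qquad p_1X+p_2X=2X(1).
\end{equation}
The projections of $X$ to $\fk$ and $\fg$ are
\begin{equation}\label{proj}
X_\fk=X-\tfrac14L_{p_1X},\qquad X_\fg=X_\fk-\tfrac1{12}(L_{qX}+2R_{qX}).
\end{equation}
Note that $p=(p_1,p_2)$ restricts to a $G$-equivariant map $Gr_2(\R^8)\rightarrow S^6\times S^6$. The next lemma plays the role of \cite[Lemma 3.3]{DN}.

\begin{lemma}\label{brackets}
There is a constant $C$ such that, for all $X,Y\in\mathfrak{so}(8)$,
$$|p_1X\wedge p_1Y|+|qX\wedge qY|\leq C\big(|[X,Y]|+|[X_\fk,Y_\fk]|+|[X_\fg,Y_\fg]|\big).$$
\end{lemma}

\begin{proof}
Let $(\mathfrak a,\mathfrak b)$ be $(\mathfrak{so}(8),\fk)$ or $(\fk,\fg)$, and write $\mathfrak a=\mathfrak b\oplus\mathfrak c$ orthogonally. Since $[\mathfrak b,\mathfrak c]\subseteq\mathfrak c$, any $X,Y\in\mathfrak a$ satisfy $[X_{\mathfrak c},Y_{\mathfrak c}]_{\mathfrak b}=[X,Y]_{\mathfrak b}-[X_{\mathfrak b},Y_{\mathfrak b}]$. The map $(x,y)\mapsto[x,y]_{\mathfrak b}$ on $\mathfrak c$ is non-zero, because $\mathfrak b$ acts non-trivially on $\mathfrak c$. As $G$ is transitive on orthonormal pairs in $\mathfrak c\cong\Imo$, the norm $|[x,y]_{\mathfrak b}|$ is a fixed positive multiple of $|x\wedge y|$. Now use \eqref{proj}.
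\end{proof}

For perpendicular $2$-planes $A,B\subseteq\OO$, consider the torus
$$T(A,B)=\{u\wedge v: u\in A,\ v\in B,\ |u|=|v|=1\}.$$
It has a standard flat connection, for which the angles of $u$ and $v$ are affine coordinates. We call the pair $\{A,B\}$ \textit{complex} if both planes are invariant under $L_n$ for some unit $n\in\Imo$. The torus of a complex pair has \textit{type I} if $1\in A\cup B$, and \textit{type II} if $1\perp A+B$. The pairs of each type form a single $G$-orbit.

A type I pair has the form $A=1\wedge n$, $B=v\wedge nv$, with $v\perp 1,n$. Every plane $B=v\wedge v'$ in $\Imo$ occurs, with $n=n(B)=vv'$, and we denote the torus by $T_B$. The sum $A+B$ is a quaternion subalgebra, in which \eqref{pform} gives
$$p\big(e^{\vartheta n}\wedge e^{yn}v\big)=\big(e^{(y+\vartheta)n}v,\ e^{(y-\vartheta)n}v\big).$$
So $p$ is an affine diffeomorphism from $T_B$ onto $S(B)\times S(B)$, where $S(B)$ is the unit circle of $B$.

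About type II tori we need the following fact. Here tangent vectors to the Grassmannian are viewed as elements of $\Lambda^2\OO$.

\begin{lemma}\label{typeII}
Let $P$ lie on a type II torus $T$, let $X\in T_PT$, and let $V\in T_PGr_2(\R^8)$. Then $p_1P+p_2P=0$, and $\varphi(p_aP,\ p_1V+p_2V,\ p_aX)=0$ for $a=1,2$.
\end{lemma}

\begin{proof}
Write $P=u\wedge v$ with $u\in A$ and $v\in B$. Both $1$ and $n$ are perpendicular to $A+B$. The first claim follows from \eqref{pform}. Since $V=u'\wedge v+u\wedge v'$ for some $u',v'$, the vector $p_1V+p_2V=2V(1)$ lies in $P$. Multiplication by $p_aP=\pm uv$ preserves $P$, so it suffices to show that $p_aX\perp P$.

For $X=nu\wedge v$, we have $p_aX=\pm(nu)v$. This is perpendicular to $v$, and $\varphi(nu,v,u)=\langle u(nu),v\rangle=\langle n,v\rangle=0$. The case $X=u\wedge nv$ is the same.
\end{proof}

\section{Construction of the Metric}\label{metric}

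We treat $M=Gr_2(\R^8)$ and $M=S^m\times S^m$ together. Fix $t>0$, and set $\alpha_1=2$ and $\alpha_2=3$. We first define a background metric $g$ by Cheeger deformation \cite{Ch}. It is easiest to describe on covectors.

Let $M=Gr_2(\R^8)$. We identify $\xi\in T_P^*M$ with the element $X$ of $\mathfrak m_P=P\wedge P^\perp$ satisfying $\langle X,Z\rangle=\xi([Z,P])$ for all $Z\in\mathfrak{so}(8)$. Give $M$ the symmetric metric with dual norm squared $\frac12|X|^2$. Give $K$ and $G$ the bi-invariant metrics $\langle\cdot,\cdot\rangle$ and $\frac2{3t}\langle\cdot,\cdot\rangle$. The map
$$M\times K\times G\rightarrow M,\qquad (P,\kappa,\gamma)\mapsto\gamma\kappa P,$$
is the quotient by a free isometric action of $K\times G$. We let $g$ be the submersion metric, which is $G$-invariant. The vector $g$-dual to $X$ has horizontal lift $\big(\frac12[X,P],X_\fk,\frac{3t}2X_\fg\big)$ at $(P,I,I)$. In particular,
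\begin{equation}\label{dual}
|X|_g^2=\tfrac12|X|^2+|X_\fk|^2+\tfrac{3t}2|X_\fg|^2.
\end{equation}

Now let $M=S^m\times S^m$, with projections $p_1,p_2$ to the factors. On $\widetilde M=S^m\times S^m\times SO(m+1)$, scale the unit round metrics by $\alpha_1^{-1}$ and $\alpha_2^{-1}$, and use $t^{-1}\langle\cdot,\cdot\rangle$ on the group. Let $g$ be the submersion metric for $\pi(u,v,\rho)=(\rho u,\rho v)$. The vector dual to a covector $\xi=(\xi_1,\xi_2)$ has horizontal lift $(\alpha_1\xi_1,\alpha_2\xi_2,t\mu(\xi))$ at $\rho=I$, where $\mu(\xi)=p_1\wedge\xi_1+p_2\wedge\xi_2$. Thus
\begin{equation}\label{dual2}
|\xi|_g^2=\alpha_1|\xi_1|^2+\alpha_2|\xi_2|^2+t|\mu(\xi)|^2.
\end{equation}
Here the tori of \textit{type I} are the $T_B=S(B)\times S(B)$ for $2$-planes $B\subseteq\R^{m+1}$. Those of \textit{type II} are the $S(A)\times S(B)$ with $A\perp B$; there are none if $m=2$.

In both cases, let $\mathcal G$ be the compact manifold of tangent $2$-planes of $M$, with an auxiliary metric. The tangent planes to the tori of the two types form disjoint closed submanifolds $\ZI$ and $\ZII$ of $\mathcal G$, each a torus bundle over a homogeneous space. Note that $\dim\ZI=\dim M$.

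\begin{proposition}\label{clean}
The tori of types I and II are totally geodesic for $g$, and $g$ induces their standard flat connections. There is a constant $C>0$ such that
$$\sec_g(\sigma)\geq C^{-1}\dist(\sigma,\ZI\cup\ZII)^2\qquad\text{for all }\sigma\in\mathcal G.$$
\end{proposition}

\begin{proof}
We use $g$ to identify tangent planes with planes of covectors, and begin with $Gr_2(\R^8)$. Consider a torus $T=T(A,B)$ of either type, with $A=u\wedge nu$ and $B=v\wedge nv$. By \eqref{pform}, $p_1$ and $q$ map $A$ and $B$ into $\R n$. So for $X\in\spn\{A,B\}$, both $X_\fk$ and $X_\fg$ are combinations of $X$, $L_n$ and $1\wedge n$. Each of these preserves $A$ and $B$, and hence generates translations of $T$. The geodesic with initial covector $X$ at $P\in T$ is
$$\tau\mapsto\exp(\tfrac{3t}2\tau X_\fg)\exp(\tau X_\fk)\exp(\tfrac12\tau X)P,$$
so it is an affinely parametrized line in $T$. These geodesics have a $2$-dimensional space of initial vectors, which proves the first claim. It also shows that $T_PT$ corresponds to $\spn\{A,B\}$.

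Next, let $\sigma$ have an orthonormal basis $X,Y\in\mathfrak m_P$. By O'Neill's formula \cite{On}, $\sec_g(\sigma)$ is at least a fixed positive multiple of $|[X,Y]|^2+|[X_\fk,Y_\fk]|^2+|[X_\fg,Y_\fg]|^2$. Write $\sec_g(\sigma)=\varepsilon^2$. By Lemma \ref{brackets},
\begin{equation}\label{small}
|[X,Y]|+|p_1X\wedge p_1Y|+|qX\wedge qY|=O(\varepsilon).
\end{equation}
We move $\sigma$ into $\ZI\cup\ZII$ in three steps of length $O(\varepsilon)$. The left side of \eqref{small} is Lipschitz on $\mathcal G$, so \eqref{small} persists after each step.

The abelian planes in $\mathfrak m_P$ form one orbit of the isotropy group. At such a plane, take $\dot X,\dot Y\in\mathfrak m_P$ perpendicular to it. Then $[\dot X,Y]+[X,\dot Y]=0$ iff $\lambda(Y)\dot X_\lambda=\lambda(X)\dot Y_\lambda$ for every restricted root $\lambda$. This says that $(\dot X,\dot Y)=([W,X],[W,Y])$ for some $W$ in the isotropy algebra. So the derivative of the bracket is injective transversally to the orbit, and $|[X,Y]|$ bounds a multiple of the distance to it. We may therefore assume that $\sigma$ is spanned by $A=u\wedge u'$ and $B=v\wedge v'$, where $u,v,u',v'$ are orthonormal and $P=u\wedge v$.

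Now $n=p_1A=u'\bar u$ and $p_1B=v'\bar v$ are unit vectors, and $u'=nu$. After changing the sign of $v'$ if necessary, \eqref{small} gives $|v'-nv|=|v'\bar v-n|=O(\varepsilon)$. The vectors $u,v,nu,nv$ are orthonormal, so we may replace $v'$ by $nv$. The pair $\{A,B\}$ is then complex.

Finally, write $1=o_1+o_2+o_3$ according to $\OO=A\oplus B\oplus(A+B)^\perp$. Since $qX=4X(1)-p_1X$, we have $qA=n(3o_1-o_2-o_3)$ and $qB=n(-o_1+3o_2-o_3)$. Hence
$$|qA\wedge qB|^2=64|o_1|^2|o_2|^2+16|o_1|^2|o_3|^2+16|o_2|^2|o_3|^2.$$
One $o_j$ has length at least $1/\sqrt3$, so the other two are $O(\varepsilon)$. Thus $1$ is within $O(\varepsilon)$ of a unit vector in $A$, $B$ or $(A+B)^\perp$. Some element of $K$ within $O(\varepsilon)$ of the identity moves this vector to $1$. As $K$ preserves complex pairs, that element moves $\sigma$ into $\ZI\cup\ZII$.

For $S^m\times S^m$, the first claim follows in the same way by projecting horizontal geodesics. If $\xi,\eta$ is an orthonormal basis of $\sigma$, O'Neill's formula bounds $\sec_g(\sigma)$ below by a multiple of
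$$|\xi_1\wedge\eta_1|^2+|\xi_2\wedge\eta_2|^2+|[\mu(\xi),\mu(\eta)]|^2.$$
The first two terms vanish exactly on planes with a basis $(\xi_1,0),(0,\eta_2)$, and their sum has positive Hessian transversally to those planes. So we may assume $\sigma$ has this form. Then $A=\mu(\xi)$ and $B=\mu(\eta)$ are oriented planes. The map $B\mapsto[A,B]$ is a Killing field on $Gr_2(\R^{m+1})$, so its length bounds a multiple of the distance to its zero set. That set is $\{B=\pm A\}\cup\{B\perp A\}$, as required.
\end{proof}

The two cases are linked by the following lemma.

\begin{lemma}\label{restrict}
Let $\HH\subseteq\OO$ be any quaternion subalgebra. Then $N=Gr_2(\HH)$ is totally geodesic in $(Gr_2(\R^8),g)$, and $p$ is an isometry from $N$ onto $(S^2\times S^2,g)$, where $S^2\subseteq\operatorname{Im}\HH$.
\end{lemma}

\begin{proof}
Let $\iota\in G$ be the involution with fixed algebra $\HH$. Then $N$ is a component of the fixed point set of the isometry $\iota$, and $p|_N$ is the usual diffeomorphism onto $S^2\times S^2$. A covector $\xi$ of $N$, extended by zero on the normal space, is $\iota$-invariant. So it corresponds to an element $X\in\Lambda^2\HH$.

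Put $\mu_a=p_a\times\xi_a$. For $x\in\operatorname{Im}\HH$, the elements $L_x$ and $R_x$ generate the vector fields $(2x\times p_1,0)$ and $(0,-2x\times p_2)$. Hence $p_1X=2\mu_1$ and $p_2X=-2\mu_2$. On $\Lambda^2\HH$ we have $2|X|^2=|p_1X|^2+|p_2X|^2$. With \eqref{proj}, this gives
$$|X|^2=2|\mu_1|^2+2|\mu_2|^2,\quad |X_\fk|^2=|\mu_1|^2+2|\mu_2|^2,\quad |X_\fg|^2=\tfrac23|\mu_1+\mu_2|^2.$$
So \eqref{dual} becomes \eqref{dual2}.
\end{proof}

We now define the perturbation. For the Grassmannian, let $\mathbb V=\Imo$, with $\varphi$ as above. For $S^m\times S^m$, let $\mathbb V=\R^{m+1}$ and $\varphi(x,y,z)=x\wedge y\wedge z$. Products of $1$-forms are symmetric, $\xi\eta=\frac12(\xi\otimes\eta+\eta\otimes\xi)$, and values in $\Lambda^3\mathbb V$ are paired by the inner product. From now on, $a\in\{1,2\}$ and $b$ denotes the other index.

For $e\in\mathbb V$, define a function and $1$-forms on $M$ by
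$$c=\langle p_1,p_2\rangle,\qquad\theta_a=\varphi(p_a,p_b,dp_a),\qquad\omega_a^e=\varphi\big(p_a,\ c^2dp_a+\langle p_b,dp_a\rangle p_b,\ e\big).$$
Given $e_1,e_2\in\mathbb V$, set
\begin{align*}
h_a&=2c\Big(\theta_a+\frac{t}{\alpha_b}\,c\,\theta_b\Big)\big(\omega_a^{e_a}-2\omega_b^{e_a}\big)+2t\Big(\frac1{\alpha_b}+\frac2{\alpha_a}\Big)c\,\theta_a\,\omega_b^{e_a},\\
k_a&=\alpha_a\Big(\big(\omega_1^{e_a}+\omega_1^{e_b}\big)^2-c^2\big(c\,\omega_1^{e_a}-\omega_1^{e_b}\big)^2\Big).
\end{align*}
Our metrics are
\begin{equation}\label{gs}
g_s=g+sh+s^2k,\qquad h=h_1+h_2,\qquad k=k_1+k_2,
\end{equation}
where first $t$ and then $s$ will be chosen small. They are real analytic, and invariant under the stabilizer of $e_1$ and $e_2$ in $G$, respectively $O(m+1)$.

On a type I torus $T_B$, identify the oriented plane $B$ with $\C$, and write $p_a=e^{ix_a}$ and $\delta=x_1-x_2$. Then $c=\cos\delta$. For $X$ tangent to $T_B$ and $V$ tangent to $M$, we have
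\begin{equation}\label{ontorus}
\theta_a(V)=\sin(x_b-x_a)\,\varphi(B,dp_a(V)),\qquad\omega_a^e(X)=dx_a(X)\,\varphi(B,e).
\end{equation}
Thus $\theta_a$, and hence $h$, restricts to zero on every type I torus.

Let $w_a=w_a(B)$ be the component of $e_a$ along $n(B)$ in the Grassmannian case, and its component in $B^\perp$ in the product case. In both cases, $\langle\varphi(B,e_a),\varphi(B,y)\rangle=\langle w_a,y\rangle$ for all $y\in\mathbb V$. We write $|w|^2=|w_1|^2+|w_2|^2$.

\section{The Second Variation along a Flat Torus}\label{var}

For the moment, let $T$ be a totally geodesic flat surface in any Riemannian manifold, and let $h$ be any symmetric $2$-tensor. For $X,Y$ tangent to $T$, define a covector $S_h(X,Y)$ by
$$2S_h(X,Y)(V)=(\nabla_Xh)(Y,V)+(\nabla_Yh)(X,V)-(\nabla_Vh)(X,Y).$$
If $X,Y$ are coordinate fields of an affine parametrization of $T$, and $V$ is the variation field of any variation of this parametrization, then
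\begin{equation}\label{koszul}
2S_h(X,Y)(V)=Xh(Y,V)+Yh(X,V)-Vh(X,Y).
\end{equation}
For $g_s=g+sh+s^2k$ and parallel $X,Y$, the Koszul formula reads
\begin{equation}\label{conn}
g_s(\nabla^s_XY,\cdot)=sS_h(X,Y)+s^2S_k(X,Y).
\end{equation}

\begin{lemma}\label{taylor}
Suppose $h$ restricts to zero on $T$, and write $S=S_h$. Let $E_1,E_2$ be a parallel frame on $T$, and let $\nu=(\nu_1,\nu_2)$ be a pair of normal vectors at a point. As a function of $(s,\nu)$, the quantity $R_{g_s}(E_1+\nu_1,E_2+\nu_2,E_2+\nu_2,E_1+\nu_1)$ has no constant or linear term. Its quadratic term is
\begin{align*}
\cQ(s,\nu)={}&\cH(\nu)+2s\big(\mathcal C(E_2)(\nu_1)-\mathcal C(E_1)(\nu_2)\big)\\
&+s^2\big(|S(E_1,E_2)|^2-\langle S(E_1,E_1),S(E_2,E_2)\rangle\big)\\
&+s^2\big(E_1E_2\,k(E_1,E_2)-\tfrac12E_1E_1\,k(E_2,E_2)-\tfrac12E_2E_2\,k(E_1,E_1)\big),
\end{align*}
where $\cH$ depends only on $g$, and $\mathcal C(X)=(\nabla_{E_1}S)(E_2,X)-(\nabla_{E_2}S)(E_1,X)$.
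\end{lemma}

\begin{proof}
By \eqref{koszul}, $S(X,Y)$ annihilates vectors tangent to $T$. By \eqref{conn}, the second fundamental form of $T$ is dual to $sS+O(s^2)$. The induced metric is $g+s^2k$. So the Gauss equation gives the terms without $\nu$, the last line being the intrinsic curvature. The terms linear in $\nu$ are $2R_{g_s}(E_1,E_2,E_2,\nu_1)-2R_{g_s}(E_1,E_2,E_1,\nu_2)$, and the Codazzi equation gives $R_{g_s}(E_1,E_2,X,\nu_j)=s\,\mathcal C(X)(\nu_j)+O(s^2)$.
\end{proof}

We return to the metrics \eqref{gs}.

\begin{lemma}\label{persist}
The type II tori, and the type I tori with $w=0$, are flat and totally geodesic for every $g_s$. Their tangent planes are critical points of $\sec_{g_s}:\mathcal G\rightarrow\R$.
\end{lemma}

\begin{proof}
For the first claim, \eqref{conn} shows that it suffices to check $S_h=S_k=0$. By \eqref{koszul}, a product of two $1$-forms which both restrict to zero on $T$ has $S=0$. On a type I torus with $w=0$, all the $\theta$'s and $\omega$'s restrict to zero by \eqref{ontorus}. On a type II torus in $S^m\times S^m$, the $\omega$'s and the forms $c\,\theta_a$ do. This settles these two cases.

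Now let $T$ be a type II torus in the Grassmannian. We have $\theta_a=\varphi(p_a,p_1+p_2,dp_a)$. By Lemma \ref{typeII}, the covector $\theta_a$ vanishes at points of $T$, and $(\nabla_V\theta_a)(X)=0$ for $X$ tangent to $T$ and all $V$. Hence $S_h=0$. The tensor $k$ is divisible by $1+c=\frac12|p_1+p_2|^2$, which vanishes to second order along $T$. Hence $S_k=0$.

Along any totally geodesic flat surface, $R(X,Y)Z=0$ and $(\nabla_WR)(X,Y)Z=0$ for tangent $X,Y,Z,W$. The first identity shows that $\sec$ is critical along the fiber of $\mathcal G$. The second, with the second Bianchi identity, gives $(\nabla_VR)(X,Y,Y,X)=0$ for all $V$. So $\sec$ is critical in the remaining directions too.
\end{proof}

On $T_B$, write $\partial_a=\partial/\partial x_a$ and $\partial_+=\partial_1+\partial_2$. We use the frame $E_a=\alpha_a\partial_a+t\partial_+$. Then $E_1\wedge E_2=\Delta\,\partial_1\wedge\partial_2$, where $\Delta=6+5t$.

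\begin{proposition}\label{model}
There is a $t_0>0$, independent of $m$, $e_1$ and $e_2$, with the following property. If $M=S^m\times S^m$ and $0<t<t_0$, then
$$\cQ(s,\nu)\geq s^2|w|^2$$
at every point of a type I torus at which $\sin\delta\neq0$.
\end{proposition}

\begin{proof}
In this proof, the constants in $O(\cdot)$ are absolute, and a prime denotes $d/d\delta$.

\medskip
\noindent\textit{Step 1: the tensor $S$.} We can write $S(X,Y)(V)=\sum_a\langle S_a(X,Y),dp_a(V)\rangle$, where $S_1,S_2$ are symmetric tensors on $T_B$ with values in $B^\perp$. Put $\Sigma=e^{ix_1}S_1+e^{ix_2}S_2$, which has values in $\C\otimes B^\perp$.

For $\zeta\in B=\C$ and $y\in B^\perp$, the rotations generated by $\zeta\wedge y$ move $T_B$ through type I tori, with variation field given by $dp_a(V)=\re(\bar\zeta e^{ix_a})y$. For this variation the last term of \eqref{koszul} vanishes. Consider a summand $2f\theta_2\omega_j^e$ of $h$, with $f$ a polynomial in $c$, and let $e^\perp$ be the component of $e$ in $B^\perp$. By \eqref{ontorus} and \eqref{koszul}, it contributes $d(f\sin\delta\,e^{ix_2})\,dx_j\,e^\perp$ to $\Sigma$. Since $i\sin\delta\,e^{ix_2}=e^{ix_1}-ce^{ix_2}$, it contributes
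\begin{equation}\label{Sform}
f\,dx_2\,dx_j\,e^\perp\ \text{ to }S_1,\qquad\big((f\sin\delta)'(dx_1-dx_2)-cf\,dx_2\big)dx_j\,e^\perp\ \text{ to }S_2.
\end{equation}
Here $(f\sin\delta)'$ is a polynomial in $c$. Summands containing $\theta_1$ are handled by interchanging the indices.

Write $S_a=S_a^0+tS_a^1$. Applying \eqref{Sform} with $f=c$, so that $(f\sin\delta)'=\cos2\delta$, we find
\begin{equation}\label{S0}
S_a^0=w_a\,dx_1dx_2+\psi_a''\,(dx_1-dx_2)^2+\psi_a\,dx_a^2,\qquad\psi_a=-\sin^2\!\delta\;w_a-c\,w_b.
\end{equation}

For a symmetric tensor $D$ on $T_B$, let $\curl D=\partial_1D(\partial_2,\cdot)-\partial_2D(\partial_1,\cdot)$. If the coefficients of $D$ depend only on $\delta$, then $\curl D=D'(\partial_+,\cdot)$. In particular, $\curl S_a^0=\psi_a'\,dx_a$. As the coefficients of $S_a^0$ and $S_a^1$ are polynomials in $c$, both curls are $O(|w\sin\delta|)$.

\medskip
\noindent\textit{Step 2: lifting to $\widetilde M$.} Add $\pi^*(sh+s^2k)$ to the metric of $\widetilde M$. This does not change the horizontal spaces, and makes $\pi$ a Riemannian submersion onto $(M,g_s)$. Let $\rho_\phi$ be the rotation of $B$ through the angle $\phi$. Then $T_B$ has the horizontal lift
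$$(\tau_1,\tau_2)\mapsto\big(e^{i\alpha_1\tau_1},e^{i\alpha_2\tau_2},\rho_\phi\big),\qquad\phi=t(\tau_1+\tau_2),\qquad x_a=\alpha_a\tau_a+\phi.$$
This surface is flat and totally geodesic, and $\partial/\partial\tau_a$ lifts $E_a$. Let $\widetilde\cQ$ be its quadratic form from Lemma \ref{taylor}, evaluated on the horizontal lift of $\nu$. O'Neill's formula gives $\cQ\geq\widetilde\cQ$. By \eqref{koszul}, the tensor entering $\widetilde\cQ$ is $\pi^*S$.

For $Z\in\mathfrak{so}(m+1)$, the field $\rho_{\phi/2}Z\rho_{\phi/2}$ is parallel along $\rho_\phi$. So $v_1,v_2\in B^\perp$ and $\zeta\in B\wedge B^\perp=\C\otimes B^\perp$ determine a parallel normal field $(v_1,v_2,\zeta)$. The normal directions perpendicular to all of these are vertical. The image of $(v_1,v_2,\zeta)$ under $d\pi$ has components $v_a+\re(\bar\zeta e^{i(x_a-\phi/2)})$. Hence, extending the inner product complex bilinearly,
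$$(\pi^*S)(v_1,v_2,\zeta)=\langle S_1,v_1\rangle+\langle S_2,v_2\rangle+\re\langle e^{-i\phi/2}\Sigma,\bar\zeta\rangle.$$

The normal vectors of $T_B$ are dual to the covectors $(\eta_1,\eta_2)\in B^\perp\oplus B^\perp$. Their horizontal lifts have $v_a=\alpha_a\eta_a$ and $\zeta=te^{-i\phi/2}\sum_ae^{ix_a}\eta_a$. On such a lift, the tensor $\mathcal C(X)$ of Lemma \ref{taylor} takes the value $\Delta\sum_a\langle\Lambda_a(X),\eta_a\rangle$, where
\begin{align}
\Lambda_a&=\alpha_a\curl S_a+t\re\big(e^{i\phi/2-ix_a}\curl(e^{-i\phi/2}\Sigma)\big)\notag\\
&=(\alpha_a+t)\curl S_a+tc\curl S_b-t\sin\delta\;S_b(\partial_a,\cdot)+O(t^2|w\sin\delta|).\label{Lambda}
\end{align}
The error term comes from $d\phi=O(t)$.

Write the covectors dual to $\nu_1$ and $\nu_2$ as $(y_1+z_1,\,y_2)$ and $(y_1,\,y_2+z_2)$. Adding the curvatures of the three factors of $\widetilde M$ gives
\begin{align}
\widetilde\cH&=\alpha_1^3|y_1|^2+\alpha_2^3|y_2|^2+\tfrac14t^3\,|e^{ix_1}z_1-e^{ix_2}z_2|^2\notag\\
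&\geq\alpha_1^3|y_1|^2+\alpha_2^3|y_2|^2+\tfrac18t^3\sin^2\!\delta\;(|z_1|^2+|z_2|^2).\label{hess}
\end{align}
The part of $\widetilde\cQ$ which is linear in $s$ is
\begin{equation}\label{mixed}
2s\Delta\Big(\sum_a\langle\Lambda_a(E_2-E_1),y_a\rangle+\langle\Lambda_1(E_2),z_1\rangle-\langle\Lambda_2(E_1),z_2\rangle\Big).
\end{equation}

\medskip
\noindent\textit{Step 3: the coefficients of $z_1$ and $z_2$.} The bound \eqref{hess} is weak in the $z$ directions. The terms of order $t$ in $h$ are chosen to compensate for this: we claim that
\begin{equation}\label{cancel}
\Lambda_a(E_b)=O(t^2|w\sin\delta|).
\end{equation}
By \eqref{Lambda}, $\Lambda_a(E_b)$ has no term of order $t^0$, and its coefficient of $t$ is
\begin{equation}\label{ordert}
\Big[\alpha_a\psi_a'+\alpha_b\big(c\,\psi_b'-\sin\delta\;S_b^0(\partial_1,\partial_2)\big)\Big]+\alpha_1\alpha_2\,S_a^1(\partial_+,\partial_b)'.
\end{equation}
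We show that this vanishes for arbitrary $\alpha_1,\alpha_2$. By linearity and symmetry, we may take $h=h_2$ and omit the factor $w_2$. Then $\psi_1=-c$ and $\psi_2=-\sin^2\delta$, so $S_1^0(\partial_1,\partial_2)=-c$ and $S_2^0(\partial_1,\partial_2)=4c^2-\frac32$. For $a=1$ and $a=2$, the square bracket in \eqref{ordert} is therefore
\begin{equation}\label{pair}
\big(\alpha_1+\tfrac32\alpha_2-6\alpha_2c^2\big)\sin\delta\qquad\text{and}\qquad2(\alpha_1-\alpha_2)\,c\sin\delta.
\end{equation}

By \eqref{Sform}, the pair $\big(S_1(\partial_+,\partial_2),S_2(\partial_+,\partial_1)\big)$ equals $\big(c-2c^3,-\frac32c^2\big)$ for the tensor $2c^2\theta_1(\omega_2-2\omega_1)$. It equals $\frac12(c,\,c^2-1)$ for the tensor $2c\,\theta_2\omega_1$. These enter $\alpha_1\alpha_2S^1$ with coefficients $\alpha_2$ and $\alpha_2+2\alpha_1$. Up to additive constants, the sum is
$$\big((\alpha_1+\tfrac32\alpha_2)c-2\alpha_2c^3,\ \ (\alpha_1-\alpha_2)c^2\big).$$
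Its derivative is the negative of \eqref{pair}. This proves \eqref{cancel}.

\medskip
\noindent\textit{Step 4: completing squares.} By \eqref{hess}, \eqref{mixed} and \eqref{cancel}, the terms containing $z$ are bounded below by $-s^2\,O(t|w|^2)$. Since $\Lambda_a(E_2-E_1)=\pm\alpha_a^2\psi_a'+O(t|w|)$, the terms containing $y$ are bounded below by
$$-s^2\Delta^2\Big(\sum_a\alpha_a|\psi_a'|^2+O(t|w|^2)\Big).$$
By \eqref{dual2} and \eqref{S0}, the second line of the formula in Lemma \ref{taylor} is
$$s^2\Delta^2\Big(\sum_a\alpha_a\big(\tfrac14|w_a|^2-\langle w_a+\psi_a,\psi_a''\rangle\big)+O(t|w|^2)\Big).$$
Finally, $w_a+\psi_a=c(c\,w_a-w_b)$. So $k_a$ restricts to $\alpha_a\big(|w_1+w_2|^2-|w_a+\psi_a|^2\big)dx_1^2$ on $T_B$, and the third line is
$$s^2\Delta^2\sum_a\alpha_a\big(|\psi_a'|^2+\langle w_a+\psi_a,\psi_a''\rangle\big).$$
When we add these, the terms containing $\psi_a$ cancel, and
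$$\widetilde\cQ\geq s^2\Delta^2\Big(\tfrac14\sum_a\alpha_a|w_a|^2-O(t|w|^2)\Big).$$
This is at least $s^2|w|^2$ for small $t$.
\end{proof}

\begin{corollary}\label{grass}
The conclusion of Proposition \ref{model} also holds for $M=Gr_2(\R^8)$.
\end{corollary}

\begin{proof}
The torus $T_B$ lies in $N=Gr_2(\HH)$, where $\HH=\spn\{1,n(B)\}+B$. Let $\iota$ be the corresponding involution, and split $e_a=e_a^++e_a^-$ into its components in $\HH$ and $\HH^\perp$. As $h$ is linear in $(e_1,e_2)$, it splits as $h^++h^-$.

The tensor $h^-$ is a sum of products of two $1$-forms which restrict to zero on $T_B$, so $S_{h^-}=0$. The tensor $h^+$ is $\iota$-invariant, so $S_{h^+}$ annihilates the normal bundle of $N$. That bundle is parallel, so $\mathcal C$ annihilates it too. Moreover, $\cH$ is $\iota$-invariant and non-negative. Splitting $\nu=\nu^++\nu^-$ into parts tangent and normal to $N$, we obtain
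$$\cQ(s,\nu)=\cQ^N(s,\nu^+)+\cH(\nu^-)\geq\cQ^N(s,\nu^+),$$
where $\cQ^N$ is the quadratic form of the family $g_s|_N$.

On $\operatorname{Im}\HH$, the form $\varphi$ is a unit volume form, and $\omega_j^{e_a^-}$ restricts to zero on $N$. So by Lemma \ref{restrict}, $g_s|_N$ is the family \eqref{gs} on $S^2\times S^2$ for the vectors $e_1^+,e_2^+$. These vectors give the same $w_1,w_2$, and Proposition \ref{model} applies.
\end{proof}

\section{Almost Positive Curvature}\label{apc}

Fix $t\in(0,t_0)$. Let $U\subseteq\mathbb V$ have dimension $1$ or $2$. In the first case, let $e_1\in U$ be a unit vector and let $e_2=0$. In the second, let $e_1,e_2$ be an orthonormal basis of $U$. Let $\cZ_0\subseteq\ZI$ be the set where $w=0$.

\begin{theorem}\label{planes}
For all sufficiently small $s\neq0$, the metric $g_s$ is non-negatively curved, and its set of zero-curvature planes is $\cZ_0\cup\ZII$.
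\end{theorem}

\begin{proof}
Put $F(s,\sigma)=\sec_{g_s}(\sigma)$. Below, $C$ denotes various positive constants independent of $s$ and $\sigma$. By Proposition \ref{clean} and compactness, $F$ is positive outside any fixed neighborhood of $\ZI\cup\ZII$ once $s$ is small.

Along $\ZII$, the function $F(s,\cdot)$ and its differential vanish by Lemma \ref{persist}. Its normal Hessian is positive definite at $s=0$ by Proposition \ref{clean}. So for small $s$, we have $F\geq C^{-1}\dist(\cdot,\ZII)^2$ on a fixed neighborhood of $\ZII$.

Near $\ZI$, use tubular coordinates $(z,r)$, with $z\in\ZI$ and $r$ normal to $\ZI$ in $\mathcal G$. By Proposition \ref{clean} and Lemma \ref{taylor}, every point of $\{0\}\times\ZI$ is a critical zero of $F$. Taylor's theorem therefore gives
$$F=s^2f_0(s,z)+sf_1(s,z)(r)+f_2(s,z,r)(r,r),$$
with smooth coefficients and with $f_2(0,z,0)$ positive definite.

By Lemma \ref{persist}, $f_0$, $d_zf_0$ and $f_1$ vanish on $\cZ_0$ for all $s$. We also have $\dist(z,\cZ_0)\leq C|w|$. Indeed, in the Grassmannian case, an element of $G$ within $C|w|$ of the identity moves $n(B)$ into $U^\perp$. In the product case, a rotation of that size moves $B$ to a plane containing $U$. It follows that
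$$|f_0|+|\partial_sf_0|\leq C|w|^2,\qquad|f_1|+|\partial_sf_1|\leq C|w|.$$
Let $F_2=s^2f_0(0,z)+sf_1(0,z)(r)+f_2(0,z,0)(r,r)$. These bounds give
\begin{align}
|F-F_2|&\leq C(|s|+|r|)\big(|r|^2+s^2|w|^2\big),\label{rem}\\
F_2&\geq C^{-1}|r|^2-Cs^2|w|^2.\label{crude}
\end{align}

We claim that also
\begin{equation}\label{fine}
F_2\geq C^{-1}s^2|w|^2.
\end{equation}
As in \cite{BH}, by continuity it suffices to prove this on the dense set where $\sin\delta\neq0$. There $B=\spn\{p_1,p_2\}$ is determined smoothly by the base point. So the projection $\ZI\rightarrow M$ is an immersion at $z$, and hence a local diffeomorphism. Thus the tangent space to the fiber of $\mathcal G$ is a complement to $T_z\ZI$.

Now $F_2$ is half the Hessian of $F$ at $(0,z)$, and that Hessian has $T_z\ZI$ in its kernel. We may therefore replace $r$ by a vector tangent to the fiber. On such vectors, half the Hessian is $\cQ/|E_1\wedge E_2|_g^2$. So \eqref{fine} follows from Proposition \ref{model} and Corollary \ref{grass}.

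A suitable convex combination of \eqref{crude} and \eqref{fine} gives $F_2\geq C^{-1}(|r|^2+s^2|w|^2)$. By \eqref{rem}, $F$ satisfies an inequality of the same form when $|s|$ and $|r|$ are small. Hence, for $s\neq0$, the function $F$ is positive near $\ZI$ except on $\cZ_0$, where it vanishes by Lemma \ref{persist}.
\end{proof}

\section{The Zero-Curvature Points}\label{zero}

It remains to find the image of $\cZ_0\cup\ZII$ in $M$. We fix $s$ as in Theorem \ref{planes}.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $1_P$ denote the projection of $1$ to $P$. Every $P$ can be written as $u\wedge v$, where $u=\cos\vartheta+n\sin\vartheta$ and $n,v\in\Imo$ are orthonormal. Then $1_P=u\cos\vartheta$, and $P\in T_B$ for $B=v\wedge nv$. This torus has $w=0$ iff $n\perp U$. So $1_P\perp U$ on the type I tori with $w=0$. On the type II tori, $1_P=0$.

Conversely, suppose $1_P\perp U$. If $\cos\vartheta\neq0$, we may take $n\perp U$: this is automatic when $\sin\vartheta\neq0$, and otherwise we are free to choose $n$. So $P$ lies on a type I torus with $w=0$. If $\cos\vartheta=0$, then $u$ and $v$ are imaginary. For any unit $n'\perp1,u,v,uv$, the planes $u\wedge n'u$ and $v\wedge n'v$ define a type II torus through $P$.
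\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The map $B\mapsto n(B)\in S^6$ is $G$-equivariant, hence a submersion. So $\cZ_0$ is a compact manifold of dimension $12-\dim U$. The points with a zero-curvature plane form the union of its image with the $10$-dimensional submanifold $Gr_2(\Imo)$. This closed set has measure zero in the $12$-manifold $Gr_2(\R^8)$, so $g_s$ is almost positively curved.

If $\dim U=1$, the metric is $SU(3)$-invariant. If $\dim U=2$, the exceptional set has codimension two, and its complement is connected by transversality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Take $U=\R e_1$, so that $g_s$ is $O(m)$-invariant. On a type II torus we have $\langle p_1,p_2\rangle=0$, and on a type I torus with $w=0$ we have $p_1\wedge p_2\wedge e_1=0$. For $m\geq2$, each of these equations defines a closed, nowhere dense subset of $S^m\times S^m$.
\end{proof}

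\end{document}
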